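\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\E}{\mathcal E}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\HH}{\mathcal H}

\begin{document}
\title[The PI-exponent of a finite-dimensional algebra]{The PI-exponent of a finite-dimensional algebra exists and is algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite-dimensional algebra over any field, associative or not, has a PI-exponent. The same holds for the graded exponent of an arbitrary grading. The codimensions agree with the powers of the exponent up to polynomial factors. We give a formula for the exponent in terms of submultiplicative norms. It shows that the exponent is an algebraic number and that only finitely many values occur in each dimension. As applications, the graded and ordinary exponents of a finite-dimensional Lie superalgebra coincide, and the exponent of a solvable Lie superalgebra can be irrational.
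\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be a finite-dimensional algebra over a field $K$, not necessarily associative. We allow $A$ to carry a set $\HH$ of linear operators, possibly empty, with no compatibility assumed. A \emph{monomial} in a finite set of variables is a formal expression, built with the product and the operators, in which each variable occurs exactly once. Let $P_n(A)\subseteq\Hom(A^{\otimes n},A)$ be the span of the maps defined by monomials in $x_1,\dots,x_n$, and put
\[
c_n(A)=\dim P_n(A).
\]

For $\HH=\emptyset$ this is the usual codimension of the identities of $A$. If $A$ is graded by a groupoid and $\HH$ consists of the projections onto the homogeneous components, it is the graded codimension $c_n^{gr}(A)$ of \cite{RZ17}. Indeed, $P_n(A)$ is then the direct sum of its restrictions to the spaces $A_{g_1}\otimes\dots\otimes A_{g_n}$, and on each of these every projection inside a monomial acts as $0$ or $1$. Codimensions of algebras with involutions, derivations or Hopf actions are also special cases.

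The \emph{PI-exponent} is $\exp(A)=\lim c_n(A)^{1/n}$, if the limit exists. The basic questions are whether it exists and what values it can take.

\subsection*{Previous results}
The following are known in characteristic zero. The exponent exists and is an integer for associative PI-algebras (Amitsur's conjecture, proved by Giambruno and Zaicev \cite{GZ}), for finite-dimensional Lie algebras \cite{Z02}, and for finite-dimensional Jordan and alternative algebras \cite{GSZ}. With no identities assumed, it exists in dimension two \cite{GMZ07} and for finite-dimensional simple algebras \cite{GZ12}. Repov\v s and Zaicev \cite{RZ17} extended the last result to graded simple algebras over commutative semigroups, and Gordienko \cite{Go} to $H$-simple algebras with a generalized $H$-action. In infinite dimension every real number greater than $1$ is an exponent \cite{GMZ08}, and the limit can fail to exist even when $c_n$ is exponentially bounded \cite{Z14}.

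For general finite-dimensional algebras existence has remained open; see the introductions of \cite{RZ16,RZ20}. In \cite{ZR24} the question is asked even for solvable Lie superalgebras. We settle it in full.

\begin{theorem}\label{main}
Let $A$ be a finite-dimensional algebra with operators over any field.
\begin{enumerate}
\item The limit $\alpha=\exp(A)$ exists. Either $c_n(A)=0$ for all large $n$, or $\alpha\ge1$ and there are constants $c,k>0$ such that
\[
c^{-1}n^{-k}\alpha^n\le c_n(A)\le c\,n^{k}\alpha^n\qquad(n\ge1).
\]
\item The number $\exp(A)$ is algebraic.
\item For each $d$, the exponents of all algebras of dimension at most $d$, over all fields and with all sets of operators, form a finite set.
\end{enumerate}
\end{theorem}

\subsection*{The formula}
Extension of scalars does not change $c_n(A)$, so \emph{from now on $K$ is algebraically closed}. We also assume $A\neq0$, and replace $\HH$ by a finite subset with the same span.

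A \emph{norm} on a finite-dimensional space $Z$ is a function $\|\cdot\|\colon Z\to\mathbb R_{\ge0}$, vanishing exactly at $0$, such that $\|cz\|=\|z\|$ for $c\in K^\times$ and $\|z+z'\|\le\max(\|z\|,\|z'\|)$. Its balls $\{z:\|z\|\le t\}$ form a finite chain of subspaces. A basis is \emph{orthogonal} if every ball is spanned by a subset of it. The \emph{mass} of the norm is $\sum\|u\|$, summed over any orthogonal basis.

Let $M\subseteq\End A$ be the unital associative algebra generated by $\HH$ and the left and right multiplications. An \emph{ideal} of $A$ is an $M$-submodule. The simple $M$-modules, taken up to isomorphism, are the composition factors of $A$. If $V$ is one of them, then $av$, $va$ and $hv$ are defined for $a\in A$, $v\in V$, $h\in\HH$.

For a set $S$ of simple $M$-modules, let $N_S$ be the largest ideal with $N_SV=VN_S=0$ for all $V\in S$, and put $B_S=A/N_S$. A \emph{compatible system} consists of a norm on $B_S$ and a norm on each $V\in S$ such that
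\[
\|bz\|\le\|b\|\,\|z\|,\qquad \|zb\|\le\|b\|\,\|z\|,\qquad \|hz\|\le\|z\|
\]
for all $b\in B_S$, $h\in\HH$, and all $z$ in $B_S$ or in some $V\in S$. The norms equal to $1$ on all nonzero vectors form such a system. Define
\[
\alpha(S)=\inf\{\text{mass of the norm on $B_S$ in a compatible system}\}.
\]

For an ideal $I$ and a simple module $V$, let $I^V$ be the smallest ideal in $I$ such that $I/I^V$ has no composition factor $V$. An \emph{ideal expression} is built from $A$ by the operations $I\mapsto I^V$ and $(I,I')\mapsto\langle II'\rangle$, the ideal generated by the products. Its \emph{type} is the set of modules $V$ used. Call $S$ \emph{admissible} if it is the type of a nonzero ideal expression.

\begin{theorem}\label{formula}
We have $\exp(A)=\max\{\alpha(S):S\text{ admissible}\}$. In particular, if $A^2\neq0$ and $A$ has no ideals other than $0$ and $A$, then $\exp(A)$ is the least mass of a norm on $A$ satisfying $\|ab\|\le\|a\|\,\|b\|$ and $\|ha\|\le\|a\|$ for $h\in\HH$.
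\end{theorem}

\begin{theorem}\label{apps}
\begin{enumerate}
\item In characteristic different from $2$, the graded and ordinary exponents of any finite-dimensional Lie or Jordan superalgebra coincide.
\item In characteristic $0$ there is a $13$-dimensional solvable Lie superalgebra of exponent $2+2\sqrt2$.
\item In characteristic $0$ the simple periplectic Lie superalgebra $b(t)$, $t\ge3$, has exponent $t^2-1+t\sqrt{t^2-1}$.
\item In characteristic $p\ge5$ the $p$-dimensional Witt Lie algebra has exponent $\min_{s>0}\sum_{i=-1}^{p-2}s^i$, which lies strictly between $3$ and $4$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) answer the two questions raised in \cite{RZ18}; part (2) disproves the integrality conjecture made there. The number in (3) was known as an upper bound, and as the graded exponent for $t=2$; see \cite{RZ15}. Part (4) shows that the integrality theorem of \cite{Z02} fails in positive characteristic.

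\subsection*{Method}
Sections \ref{s:upper} and \ref{s:realize} show that, up to polynomial factors, $c_n(A)$ is the largest dimension of certain spaces of forms attached to the admissible sets. Section \ref{s:git} bounds these dimensions from below. The key point there is that the first-order condition for a norm of least mass is a Hilbert--Mumford semistability condition.

Admissible sets are modelled on the formulas of \cite{GZ,Z02}. Upper bounds from numerical weights appear for particular algebras in \cite{GZ12}. Absorbing traces into an alternating form is Razmyslov's device \cite{Ra}. Adjoining a flag to make a point semistable goes back to Ness and Mumford \cite{Ne}. The link between weights, entropy and symmetric groups is similar to that in the theory of tensor functionals \cite{St,CVZ}.

\section{Preliminaries}

Put $d=\dim A$. We write $a_n\lesssim b_n$ if there are constants $c,k$ with $a_n\le cn^kb_n$ for all $n\ge1$. Every monomial of degree $n+1\geq2$ contains a submonomial in exactly two variables. Replacing it by a new variable gives
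\begin{equation}\label{slow}
c_{n+1}(A)\le\tbinom{n+1}2c_2(A)\,c_n(A)\lesssim c_n(A).
\end{equation}

\subsection*{The multiplication algebra}
Fix a Wedderburn--Malcev decomposition $M=J\oplus\bigoplus_V\End V$, where $J$ is the radical. Let $\rho_V\colon M\to\End V\subseteq M$ be the projection, which is the representation on $V$. Let $E^V_{ij}$ be matrix units of $\End V$, and let $1_V$ be its unit. A module has $V$ as a composition factor exactly when $1_V$ does not annihilate it. Hence $I^V=M1_VI$.

Let $I_S$ be the sum of the ideal expressions of type $S$. Then $S$ is admissible if and only if $I_S\ne0$, and
\begin{equation}\label{IS}
I_\emptyset=A,\qquad I_SI_{S'}\subseteq I_{S\cup S'},\qquad E^V_{ij}I_S\subseteq1_VI_S\subseteq I_{S\cup\{V\}}.
\end{equation}

\subsection*{Optimal norms}
Fix $S$ and write $B=B_S$. We call $B$ and the modules $V\in S$ the \emph{sorts}, and treat them as distinct spaces even if they are isomorphic. Let $\E$ be a union of bases of the sorts, with $\E_B$ the basis of $B$. Let $\C(\E)\subseteq\mathbb R^\E$ be the cone defined by the inequalities
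\begin{align*}
w(u)&\le w(u')+w(u'')&&\text{whenever $u$ occurs in the expansion of }u'u'',\\
w(u)&\le w(u')&&\text{whenever $u$ occurs in the expansion of some }hu'.
\end{align*}
The compatible systems for which $\E$ is orthogonal are exactly those given by $\|u\|=e^{w(u)}$ with $w\in\C(\E)$. Any two flags have a common adapted basis, so any two norms have a common orthogonal basis.

\begin{lemma}\label{opt}
\begin{enumerate}
\item The infimum $\alpha(S)$ is attained. It is algebraic and lies in a finite set depending only on $d$.
\item All optimal systems have the same norm on $B$. This norm is invariant under every automorphism of the sorts that preserves the operations. If the sorts are $\mathbb Z$-graded compatibly with the operations, it has a homogeneous orthogonal basis.
\item For an orthogonal basis of this norm, $\sum_{u\in\E_B}\|u\|\log\|u\|=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
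(1) Since $|\E|\le2d$, only finitely many systems of inequalities can occur, whatever $K$ and $\HH$ are. So there is a minimizing sequence with a fixed orthogonal basis $\E$. Rescale the norm on each $V$ so that its maximum is $1$, and pass to a subsequence along which every $\|u\|$ converges.

The limits satisfy the multiplicative form of the inequalities. In each $V$, the basis vectors with limit $0$ therefore span a proper submodule, so there are none. In $B$ they then span an ideal annihilating every $V\in S$, so again there are none. Thus the limit is an optimal system.

It follows that $\alpha(S)$ is the minimum of a sum of coordinates on a subset of $\mathbb R_{>0}^{\E}$ defined by inequalities of the forms $x\le x'x''$ and $x\le x'$. There are finitely many such problems in at most $2d$ variables. Their minima are algebraic by the Tarski--Seidenberg theorem.

(2) In a common orthogonal basis, two optimal systems are given by $w,w'\in\C(\E)$. Their midpoint lies in $\C(\E)$, so strict convexity of the exponential forces $w=w'$ on $\E_B$. Invariance follows. A $\mathbb Z$-grading gives an action of $K^\times$ by automorphisms, so the balls are graded subspaces.

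(3) If $w$ is optimal, then $tw\in\C(\E)$ for all $t>0$. Differentiate the mass at $t=1$.
\end{proof}

\subsection*{Products of coefficients}
A \emph{term} is a formal expression built with the products and operators from distinct variables of sort $B$ and from constants of any sort. The permitted products are $B\times B\to B$, $B\times V\to V$ and $V\times B\to V$. A \emph{coefficient} is a linear functional applied to a term. Its \emph{cost} is one plus the number of constants in the term.

For a finite set $X$ of variables, let $U_S^r(X)$ be the span of the products of coefficients whose variable sets partition $X$ and whose total cost is at most $r$. The empty product is $1$. This is a space of multilinear forms on $B_S$, and hence on $A$. It is stable under permutations of $X$, and it increases with $r$ and with $S$. Write $U_S^r(n)$ when $X=\{x_1,\dots,x_n\}$.

\begin{lemma}\label{count}
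For fixed $S$ and $r$, we have $\dim U_S^r(n)=O(\alpha(S)^n)$.
\end{lemma}

\begin{proof}
Take an orthogonal basis $\E$ of an optimal system, and choose $0<\kappa\le1$ with $\kappa\le\|u\|\le\kappa^{-1}$ for all $u\in\E$. By linearity we need only consider constants from $\E$ and functionals $u^*$ from the dual basis.

If $u^*(T)\neq0$ for some value of a term $T$, then $\|u\|\le\|T\|$, and $\|T\|$ is at most the product of the norms of the arguments and constants of $T$. So every form in $U_S^r(n)$ vanishes at $(u_1,\dots,u_n)\in\E_B^n$ unless $\prod\|u_i\|\ge\kappa^r$. The sum of $\prod\|u_i\|$ over all tuples is $\alpha(S)^n$. Hence at most $\kappa^{-r}\alpha(S)^n$ tuples satisfy this inequality.
\end{proof}

\section{The upper bound}\label{s:upper}

Let $\widetilde U_S^r(X)$ be the span of the products $\varphi_1(x_{i_1})\cdots\varphi_k(x_{i_k})F$. Here $k\le r$, the $x_{i_j}$ are distinct variables of $X$, $\varphi_j\in A^*$, and $F$ is an element of $U_S^r$ in the remaining variables. Put
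\[
\F^r(X)=\sum_S\widetilde U_S^r(X)\otimes I_S\subseteq\Hom(A^{\otimes X},A).
\]
Only admissible $S$ contribute. We omit $X$ when it is clear. The spaces $\F^r$ are stable under $M$, and a single variable lies in $\F^1$. By \eqref{IS}, $\F^r(X)\,\F^{r'}(X')\subseteq\F^{r+r'}(X\cup X')$ for disjoint $X$ and $X'$.

\begin{proposition}\label{decomp}
There is an $r$ such that every monomial, of any degree, lies in $\F^r$.
\end{proposition}

\begin{proof}
Take a composition series $A=A_0\supset\dots\supset A_\ell=0$ of ideals. We prove by induction on $j$ that there is an $r$ with the following property: for every monomial $T$ there is $t_T\in\F^r$ such that $z_T=T-t_T$ takes values in $A_j$. For $j=0$ take $t_T=0$.

Assume the statement for $j$, and put $V=A_j/A_{j+1}$. All congruences below are modulo maps with values in $A_{j+1}$.

\emph{Case 1: $A_jA_j\subseteq A_{j+1}$.} For a monomial $R$ define
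\[
\delta_R=\begin{cases}
x-t_R&\text{if $R$ is a variable }x,\\
h\,t_{R'}-t_R&\text{if }R=hR',\\
t_{R'}t_{R''}-t_R&\text{if }R=R'R''.
\end{cases}
\]
Then $\delta_R\in\F^{2r+1}$, and $\delta_R$ takes values in $A_j$. In the three cases, $z_R$ equals respectively
\[
\delta_R,\qquad \delta_R+hz_{R'},\qquad \delta_R+z_{R'}R''+R'z_{R''}-z_{R'}z_{R''},
\]
and $z_{R'}z_{R''}\equiv0$.

For each submonomial $R$ of $T$, including $T$ itself, write $T=C_RR$. Here $C_R$ is the composite of the operators and multiplications that lead from $R$ to $T$. It is an $M$-valued multilinear function of the variables outside $R$. Induction on $T$ gives
\[
z_T\equiv\sum_RC_R\,\delta_R\equiv\sum_R\rho_V(C_R)\,\delta_R.
\]
The second congruence holds because $m-\rho_V(m)$ maps $A_j$ into $A_{j+1}$ for every $m\in M$.

The matrix entries of $\rho_V(C_R)$ are coefficients of cost $2$ for the set $\{V\}$, and $E^V_{ik}I_S\subseteq I_{S\cup\{V\}}$. Thus $\rho_V(C_R)\delta_R\in\F^{2r+3}$, and $T$ is congruent to an element of $\F^{2r+3}$.

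\emph{Case 2: $A_jA_j\not\subseteq A_{j+1}$.} Put $N=N_{\{V\}}$. Then $N\cap A_j=A_{j+1}$. So there is a linear map $\pi\colon A\to A_j$ with $\pi(N)=0$ and $\pi(a)-a\in A_{j+1}$ for $a\in A_j$.

Every ideal $I$ satisfies $\pi(I)\subseteq I+A_{j+1}$. This is clear if $I\subseteq N$. Otherwise $IA_j+A_jI\not\subseteq A_{j+1}$, so $(I\cap A_j)+A_{j+1}=A_j$, and it holds again. Now
\[
T=t_T+z_T\equiv t_T+\pi(T)-\pi(t_T).
\]
By what we have just shown, $\pi(t_T)$ is congruent to an element of $\F^r$. Since $\pi$ factors through $B_{\{V\}}$, we also have $\pi(T)\equiv1_V\pi(T)\in U^1_{\{V\}}\otimes I_{\{V\}}$. So $T$ is congruent to an element of $\F^{r+1}$.
\end{proof}

With this $r$ we obtain
\begin{equation}\label{upper}
c_n(A)\le d\sum_{S\text{ admissible}}\ \sum_{k\le\min(r,n)}\binom nk d^k\dim U_S^r(n-k).
\end{equation}

\section{Realizing products of coefficients}\label{s:realize}

\begin{proposition}\label{realize}
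If $S$ is admissible and $r$ is fixed, then $\dim U_S^r(n)\lesssim c_n(A)$.
\end{proposition}

\begin{proof}
In this proof monomials may contain constants from $A$, and ``bounded'' means bounded independently of $n$. Since $M$ is finite-dimensional, it is spanned by words of bounded length in its generators. So applying an element of $M$ to a monomial gives a linear combination of monomials with boundedly many additional constants. Put $\varepsilon_V=E^V_{11}$, and let $\chi_V(m)$ be the $(1,1)$ entry of $\rho_V(m)$.

\emph{Step 1.} Since $I_S\ne0$, there is an expression with nonzero value, built from elements of $A$ by products and by applying elements of $M$, in which $1_V$ occurs for every $V\in S$. Select one occurrence of each $1_V$ and expand it as $\sum_iE^V_{i1}\varepsilon_VE^V_{1i}$. Some resulting summand is nonzero. In that summand replace the selected $\varepsilon_V$ by a variable $m_V\in M$. This defines a multilinear map $\Psi\colon M^S\to A$ with $\Psi((\varepsilon_V)_V)\ne0$.

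Put $J_V^0=\varepsilon_VM\varepsilon_V$ and $J_V^k=(\varepsilon_VJ\varepsilon_V)^k$ for $k\geq1$. As $J$ is nilpotent, we can choose $(k_V)$ with $\sum k_V$ maximal such that $\Psi$ is nonzero on $\prod_VJ_V^{k_V}$. Choose $\theta_V\in J_V^{k_V}$ and $\varphi\in A^*$ with $\varphi\Psi((\theta_V)_V)=1$. For $m\in M$ we have
\[
\theta_Vm\varepsilon_V\in\chi_V(m)\theta_V+J_V^{k_V+1}.
\]
Multilinearity and maximality therefore give
\begin{equation}\label{frame}
\varphi\Psi\bigl((\theta_Vm_V\varepsilon_V)_V\bigr)=\prod_{V\in S}\chi_V(m_V)\qquad\text{for all }m_V\in M.
\end{equation}

\emph{Step 2.} Call a composite of operators from $\HH$ and of multiplications by monomials a \emph{context}. A coefficient whose term has sort $V$ has the form $\psi(\rho_V(C)v)$, where $C$ is a context, $\psi\in V^*$ and $v\in V$.

The ideal $N_S$ is the common kernel of the functionals
\[
a\mapsto\psi((ma)v),\qquad a\mapsto\psi(v(ma))\qquad(m\in M,\ V\in S,\ v\in V,\ \psi\in V^*).
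\]
So these functionals span $B_S^*$. Hence a coefficient of sort $B$ is a linear combination of coefficients of sorts $V\in S$, with boundedly many additional constants.

Thus $U_S^r(n)$ is spanned by products of at most $r$ matrix entries $\rho_V(C)_{ij}$, where the contexts contain boundedly many constants. The factors belonging to one module $V$ can be merged:
\[
\rho_V(C_1)_{i_1j_1}\cdots\rho_V(C_k)_{i_kj_k}
=\chi_V\bigl(E^V_{1i_1}C_1E^V_{j_1i_2}C_2\cdots C_kE^V_{j_k1}\bigr).
\]
Take $m_V$ to be the argument on the right, or $m_V=1$ if there is no such factor. By \eqref{frame}, the whole product is $\varphi$ applied to a linear combination of monomials with at most $b$ constants, where $b$ is bounded.

Expand the constants in a basis of $A$. Then $U_S^r(n)$ lies in the sum of the spaces
\[
\{\varphi(f(x_1,\dots,x_n,a_1,\dots,a_k)):f\in P_{n+k}(A)\},
\]
where $k\le b$ and the $a_i$ are basis vectors. Its dimension is at most $\sum_{k\le b}d^kc_{n+k}(A)$. Now apply \eqref{slow}.
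\end{proof}

\section{The lower bound}\label{s:git}

Fix $S$ with $B=B_S\ne0$, and put $\alpha=\alpha(S)>0$. This section proves the following.

\begin{proposition}\label{lower}
There are $r$ and $b$ such that for every $n\ge1$ there is an integer $n'\in[n,n+b]$, and these integers satisfy $\alpha^n\lesssim\dim U_S^r(n')$.
\end{proposition}

Let $G=\prod_ZGL(Z)$ and $G'=\prod_ZSL(Z)$, where $Z$ runs over the sorts. The products and operators on the sorts are finitely many \emph{structure tensors}. Each lies in a space $B^*\otimes Z^*\otimes Z$ or $Z^*\otimes Z$.

A \emph{mixed tensor space} is a tensor product of sorts and their duals. A \emph{contraction} of a mixed tensor pairs off some factors $Z$ with factors $Z^*$ of the same sort. The remaining factors are \emph{free}.

We use four standard results.

\begin{itemize}
\item[(F1)] \emph{Hilbert--Mumford criterion} \cite[Proposition 2.5]{Ki}. Let a connected reductive group act linearly on $E$, let $\chi$ be a character, and let $\eta\in E$. Suppose $\langle\chi,\gamma\rangle\ge0$ for every one-parameter subgroup $\gamma$ such that $\lim_{t\to0}\gamma(t)\eta$ exists. Then for some $m\ge1$ there is a polynomial $P$ on $E$ with $P(gx)=\chi(g)^mP(x)$ and $P(\eta)\ne0$.

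\item[(F2)] \emph{First fundamental theorem} \cite{DP}. In any characteristic, the $G$-invariant linear functionals on a mixed tensor space are spanned by the complete contractions.

\item[(F3)] \emph{Haboush's theorem}, in the form established in its proof \cite{Ha}. Let $\operatorname{char}K=p>0$. For $q$ a power of $p$, let $\St_q$ be the Steinberg module of $G'$, the simple module whose highest weight is $q-1$ times the sum of the fundamental weights. If $y\ne0$ is a fixed vector in a finite-dimensional rational $G'$-module $Y$, then for all large $q$ there is a $G'$-map $Y\to\End\St_q$ sending $y$ to the identity.

\item[(F4)] \emph{Submodule theorem} \cite[Theorems 4.8 and 8.4]{Ja}. Over any field, a submodule of the permutation module $M^\lambda$ that is not orthogonal to the Specht module $S^\lambda$ contains it. The dimension of $S^\lambda$ is the number $f^\lambda$ of standard tableaux of shape $\lambda$.
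\end{itemize}

\subsection*{From the optimal norm to invariants}
Fix an optimal system. Let $b_1,\dots,b_D$ be an orthogonal basis of $B$, with norms $\nu_1\ge\dots\ge\nu_D>0$. Put $\nu_{D+1}=0$ and
\[
y_i=\nu_i-\nu_{i+1},\qquad \I=\{i:y_i>0\},\qquad y=(y_i)_{i\in\I}.
\]
Thus $\sum_iiy_i=\alpha$. For $i\in\I$ let
\[
\xi_i=\sum_{\sigma\in\mathfrak S_i}\operatorname{sgn}(\sigma)\,b_{\sigma(1)}\otimes\dots\otimes b_{\sigma(i)}\in B^{\otimes i}.
\]
Let $\eta$ be the tuple of all structure tensors and all $\xi_i$. It is a point of the corresponding direct sum $E$ of mixed tensor spaces.

\begin{lemma}\label{inv}
There are multihomogeneous $G$-invariant polynomials $P_1,\dots,P_k$ on $E$ with $P_l(\eta)=1$ and with the following property. If $y^{(l)}_i$ is the degree of $P_l$ in the summand containing $\xi_i$, then $y$ is a nonnegative real combination of the vectors $y^{(l)}$.
\end{lemma}

\begin{proof}
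For a union $\E$ of bases of the sorts, let $\widehat\C(\E)$ be the cone of pairs $(w,s)\in\C(\E)\times\mathbb R^\I$ such that
\begin{equation}\label{scond}
s_i\ge w(u_1)+\dots+w(u_i)\quad\text{whenever $u_1\otimes\dots\otimes u_i$ occurs in }\xi_i.
\end{equation}
Let $\Lambda$ be the set of $z\in\mathbb R^\I_{\ge0}$ such that $\sum z_is_i\ge0$ for all $\E$ and all $(w,s)\in\widehat\C(\E)$. Only finitely many systems of inequalities occur here, and they have integer coefficients. So $\Lambda$ is a rational polyhedral cone.

We claim that $y\in\Lambda$. Let $(w,s)\in\widehat\C(\E)$, and let $\|\cdot\|'$ be the compatible system defined by $w$. Condition \eqref{scond} says that $\xi_i$ is a sum of pure tensors $a_1\otimes\dots\otimes a_i$ with $\prod\|a_j\|'\le e^{s_i}$. This does not depend on the choice of an orthogonal basis for $\|\cdot\|'$. We may therefore assume that $\E$ is also orthogonal for the optimal system, which is then given by some $w_0\in\C(\E)$.

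Number $\E_B$ as $u_1,\dots,u_D$ so that $\|u_j\|=\nu_j$. For $\epsilon>0$ we have $w_0+\epsilon w\in\C(\E)$. Differentiating the mass at $\epsilon=0$ gives
\[
\sum_j\nu_jw(u_j)\ge0.
\]
For $i\in\I$, both $b_1,\dots,b_i$ and $u_1,\dots,u_i$ are bases of $B$ modulo the ball of radius $\nu_{i+1}$. So the coefficient of $u_1\otimes\dots\otimes u_i$ in $\xi_i$ is a nonzero determinant. Hence
\[
\sum_{i\in\I}y_is_i\ge\sum_{i\in\I}y_i\sum_{j\le i}w(u_j)=\sum_j\nu_jw(u_j)\ge0,
\]
which proves the claim.

Now let $z\in\Lambda$ be integral. Let $G\times(K^\times)^\I$ act on $E$, the $i$th coordinate of the torus scaling the summand containing $\xi_i$. Let $\chi(g,(t_i))=\prod t_i^{z_i}$. In a suitable basis $\E$, any one-parameter subgroup $\gamma$ is given by $u\mapsto t^{-w(u)}u$ and $t_i=t^{s_i}$, with $w$ and $s$ integral. The limit of $\gamma(t)\eta$ as $t\to0$ exists exactly when $(w,s)\in\widehat\C(\E)$. In that case $\langle\chi,\gamma\rangle=\sum z_is_i\ge0$.

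By (F1), for some $m\geq1$ there is a $G$-invariant polynomial that has degree $mz_i$ in the $i$th summand for each $i\in\I$ and is nonzero at $\eta$. One of its multihomogeneous components has the same properties. Apply this to a finite set of integral generators of $\Lambda$, and normalize.
\end{proof}

\subsection*{From invariants to contractions}
Let $\tau_l$ be the tensor product of the components of $\eta$, each repeated as often as the degree of $P_l$ in it. It lies in a mixed tensor space $T_l$. Since $P_l$ is multihomogeneous, there is a linear functional $\ell_l$ on $T_l$ with
\begin{equation}\label{ell}
\ell_l(g\tau_l)=P_l(g\eta)=1\qquad(g\in G).
\end{equation}

\begin{lemma}\label{contr}
There is an $a$ such that for all integers $q_1,\dots,q_k\ge0$, the tensor $\tau=\bigotimes_l\tau_l^{\otimes q_l}$ has a nonzero contraction with at most $a$ free factors.
\end{lemma}

\begin{proof}
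The centre of $G$ acts on $T_l$ by a character, which is trivial by \eqref{ell}. Let $Y_l$ be the quotient of $T_l$ by the submodule spanned by all $g\tau_l-\tau_l$. The image of $\tau_l$ in $Y_l$ is fixed, and it is nonzero by \eqref{ell}.

In characteristic $0$, complete reducibility gives an invariant functional on $T_l$ with value $1$ at $\tau_l$. The tensor product of these functionals has value $1$ at $\tau$, and (F2) proves the lemma with $a=0$.

In characteristic $p$, (F3) gives one Steinberg module $\St$ and $G'$-maps $T_l\to\End\St$ sending each $\tau_l$ to the identity. Put $T=\bigotimes_lT_l^{\otimes q_l}$. Multiplying in the algebra $\End\St$, we get a $G'$-map $T\to\End\St$ sending $\tau$ to the identity. Its target does not depend on the $q_l$.

The module $\St$ is the tensor product of Steinberg modules of the groups $SL(Z)$. Each of these is a simple Weyl module \cite[II.3.18]{Jz}. Some power $Z^{\otimes a_Z}$ contains a highest weight vector of the same weight, namely a product of alternating tensors. By the universal property of Weyl modules \cite[II.2.13]{Jz}, the Steinberg module embeds in $Z^{\otimes a_Z}$. Likewise its dual embeds in $(Z^*)^{\otimes a_Z}$. So $\End\St$ embeds as a $G'$-module in
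\[
Q=\bigotimes_ZZ^{\otimes a_Z}\otimes(Z^*)^{\otimes a_Z}.
\]

We obtain a $G'$-map $T\to Q$ that is nonzero at $\tau$. It is a $G$-map, because the centre of $G$ acts trivially on both sides. By (F2) applied to $T\otimes Q^*$, it is a linear combination of maps of the following kind: contract some factors of $T$, move the free factors to positions in $Q$, and fill the other positions with identity tensors. One of these contractions is nonzero at $\tau$. It has at most $a=2\sum a_Z$ free factors.
\end{proof}

\subsection*{From contractions to coefficients}
Given $q_1,\dots,q_k$, put
\[
m_i=\sum_lq_ly_i^{(l)},\qquad n'=\sum_{i\in\I}im_i,\qquad \xi=\bigotimes_{i\in\I}\xi_i^{\otimes m_i}\in B^{\otimes n'}.
\]
Up to the order of factors, $\tau$ is the product of $\xi$ and copies of structure tensors. Let $r=a+4d$.

\begin{lemma}\label{graph}
There is a form $F\in U_S^r(n')$ with $F(\xi)\ne0$.
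\end{lemma}

\begin{proof}
Take the contraction from Lemma \ref{contr}. Evaluate its free factors on at most $a$ vectors and covectors so as to obtain a nonzero scalar. Replacing $\xi$ by $x_1\otimes\dots\otimes x_{n'}$ in this computation defines a form $F$ with $F(\xi)\neq0$.

Draw the computation as a directed graph. The vertices are the structure tensors, variables, vectors and covectors, and the edges run from outputs to inputs. A covector has no outgoing edge, and every other vertex has exactly one. So each connected component is either a tree rooted at a covector, or a directed cycle with trees attached. The form $F$ is the product of the values of the components.

A tree gives a coefficient. All edges of a cycle have the same sort $Z$, since an operation with an input of sort $V\in S$ has output of sort $V$. So a cycle gives $\tr_Z(C)$, where $C$ is a composite of operators from $\HH$ and multiplications by terms of sort $B$.

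The number of cycles may be large, so we absorb their traces into a determinant. For $C\in\End Z$, $e=\dim Z$, and any $z_1,\dots,z_e\in Z$,
\[
\tr(C)\det(z_1,\dots,z_e)=\sum_j\det(z_1,\dots,Cz_j,\dots,z_e).
\]
Take a basis $z_1,\dots,z_e$ of determinant $1$ and iterate this identity. Any product $\tr(C_1)\cdots\tr(C_h)$ becomes a sum of determinants $\det(C'_1z_1,\dots,C'_ez_e)$. Here each $C'_j$ is a possibly empty composite of some of the $C_i$, and each $C_i$ is used exactly once. Each determinant expands into products of $e$ coefficients, which use $e$ new functionals and $e$ new constants.

Do this once for each sort. Then $F$ is a linear combination of products of coefficients of total cost at most $a+2\sum_Z\dim Z\le r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Write $y=\sum_l\beta_ly^{(l)}$ with $\beta_l\ge0$, and take $q_l=\lceil n\beta_l/\alpha\rceil$. Then $m_i-ny_i/\alpha$ is nonnegative and bounded. Hence $n\le n'\le n+b$ for a constant $b$.

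Let $\lambda$ be the partition of $n'$ with $m_i$ columns of length $i$. Its rows have lengths $\lambda_j=n\nu_j/\alpha+O(1)$. The basis tensors of $B^{\otimes n'}$ in which each $b_j$ occurs $\lambda_j$ times span a copy of $M^\lambda$, and $\xi$ is a polytabloid in it.

Restrict the forms of $U_S^r(n')$ to $M^\lambda$, and identify $M^\lambda$ with its dual by the standard bilinear form. By Lemma \ref{graph} we get a submodule that is not orthogonal to $S^\lambda$. By (F4) and Frobenius's formula, with $l_j=\lambda_j+D-j$,
\[
\dim U_S^r(n')\ge f^\lambda=\frac{n'!\,\prod_{i<j}(l_i-l_j)}{\prod_jl_j!}\ge\frac{n'!}{\prod_j(\lambda_j+D)!}.
\]
By Stirling's formula, the logarithm of the right side is
\[
-n\sum_j\frac{\nu_j}\alpha\log\frac{\nu_j}\alpha+O(\log(n+1)).
\]
This equals $n\log\alpha+O(\log(n+1))$, because $\sum\nu_j=\alpha$ and $\sum\nu_j\log\nu_j=0$ by Lemma \ref{opt}(3).
\end{proof}

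\section{Proof of Theorems \ref{main} and \ref{formula}}

Let $\alpha$ be the maximum of $\alpha(S)$ over admissible $S$. If $\alpha=0$, then $B_S=0$ for every admissible $S$, and \eqref{upper} gives $c_n(A)=0$ for $n>r$.

Suppose $\alpha>0$. Lemma \ref{count} and \eqref{upper} give $c_n(A)\lesssim\alpha^n$. For an admissible $S$ attaining the maximum, Propositions \ref{lower} and \ref{realize} and inequality \eqref{slow} give
\[
\alpha^n\lesssim\dim U_S^r(n')\lesssim c_{n'}(A)\lesssim c_n(A).
\]
In particular $c_n(A)\ge1$ for all $n$, so $\alpha\ge1$. This proves Theorem \ref{main}(1) and the formula. Parts (2) and (3) of Theorem \ref{main} follow from Lemma \ref{opt}(1).

If $A$ is simple, the only simple module is $A$ itself. The set $S=\{A\}$ is admissible and $B_S=A$. One may use the same norm on both sorts, which gives the last assertion of Theorem \ref{formula}. \qed

\section{Applications}

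A norm takes finitely many values. Hence an operator $C$ satisfying $\|Cz\|\le c\|z\|$ for all $z$, with $c<1$, is nilpotent. We use this without further comment.

\begin{proof}[Proof of Theorem \ref{apps}(1)]
Let $A$ be any superalgebra with $ab=\epsilon(-1)^{|a||b|}ba$ for a fixed sign $\epsilon$. Let $\sigma$ be the parity automorphism, and let $A'$ denote $A$ with the operator $\sigma$. Then $c_n(A')=c_n^{gr}(A)\ge c_n(A)$, and the multiplication algebra of $A'$ is $M'=M+M\sigma$.

We first show that every simple $M'$-module $V$ is simple over $M$. For odd $a$, the right and left multiplications satisfy $R_a=\epsilon L_a\sigma$. So the ideal $Q$ of $M$ generated by multiplications by odd elements is also an ideal of $M'$. If $QV\ne0$, then $Q$ maps onto $\End V$. If $QV=0$, then $\sigma$ commutes with the action of $M'$ on $V$, so it acts as a scalar. In both cases $V$ is simple over $M$.

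Let $S'$ be admissible for $A'$, and let $S$ be the set of restrictions of its members to $M$. Each $V\in S$ is isomorphic to its twist by $\sigma$. So if $I$ is a $\sigma$-stable ideal, then $I^V$ computed in $A$ is $\sigma$-stable, and it contains the corresponding ideal computed in $A'$. By induction on ideal expressions, $S$ is admissible for $A$.

The ideal $N_S$ is also $\sigma$-stable, so $B_S=B_{S'}$. By Lemma \ref{opt}(2), the optimal norm on $B_S$ is $\sigma$-invariant. On each $V\in S'$, replace the norm of an optimal system for $S$ by $\max(\|v\|,\|\sigma v\|)$. This gives a compatible system for $S'$ of the same mass. Thus $\alpha(S')\le\alpha(S)$, and $\exp(A')\le\exp(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apps}(2)]
Let $B$ be the Lie superalgebra with odd basis $f,e_1,e_2$ and central even basis $z_1,z_2$, whose only nonzero brackets are $[f,e_i]=[e_i,f]=z_i$. For $i=1,2$, let $V_i$ be the $B$-module with basis $u_i$ (even) and $v_i$ (odd), where
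\[
fu_i=v_i,\qquad e_iv_i=u_i,\qquad z_i\text{ acts as }1,
\]
and all other actions of basis elements on basis vectors are zero.

Put $W=V_1\otimes V_2$. Make $N=V_1\oplus V_2\oplus W$ a two-step nilpotent Lie superalgebra by setting $[x,x']=x\otimes x'$ for $x\in V_1$, $x'\in V_2$, with $[V_i,V_i]=0$ and $W$ central. Then $B$ acts on $N$ by superderivations, and $L=B\ltimes N$ is solvable of dimension $13$. It is $\mathbb Z$-graded by
\[
\deg e_i=1,\qquad \deg z_i=\deg u_i=0,\qquad \deg f=\deg v_i=-1.
\]

Give a homogeneous vector of degree $j$ the norm $2^{-j/2}$, with distinct degrees orthogonal. This norm is submultiplicative, so it induces a compatible system on the subquotients for every $S$. The nilpotent ideal $N$ annihilates all composition factors, so each $B_S$ is a quotient of $B$. Mass does not increase on passing to a quotient. Hence $\alpha(S)\le\sqrt2+2+2/\sqrt2=2+2\sqrt2$.

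Now let $S=\{V_1,V_2\}$, where $V_i$ is identified with $(V_i+W)/W$. We have $1_{V_i}u_i\in u_i+W$, so $[1_{V_1}u_1,1_{V_2}u_2]=u_1\otimes u_2\ne0$. Thus $S$ is admissible. Also $B_S=B$, since $B$ acts faithfully on $V_1\oplus V_2$.

By Lemma \ref{opt}(2), the optimal norm on $B$ has a homogeneous orthogonal basis. Every nonzero $z\in Kz_1+Kz_2$ acts non-nilpotently on some $V_i$, so $\|z\|\ge1$. For nonzero $e\in Ke_1+Ke_2$, the bracket $[f,e]$ is such an element, so $\|e\|\ge\|f\|^{-1}$. Therefore
\[
\alpha(S)\ge2+\|f\|+2\|f\|^{-1}\ge2+2\sqrt2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{apps}(3)]
By part (1) we may compute the graded exponent, to which the simple case of Theorem \ref{formula} applies. There is a $\mathbb Z$-grading $b(t)=L_{-1}\oplus L_0\oplus L_1$, where $L_0=\mathfrak{sl}_t$, and $L_1$ and $L_{-1}$ consist of the symmetric and the skew-symmetric $t\times t$ matrices. The group $SL_t$ acts by automorphisms and is irreducible on each component.

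By Lemma \ref{opt}(2), the components are orthogonal for the optimal norm, which takes a single nonzero value $\nu_j$ on $L_j$. From $[L_0,L_0]\ne0$ and $[L_{-1},L_1]\ne0$ we get $\nu_{-1}\nu_1\ge\nu_0\ge1$. So the mass satisfies
\[
\tbinom t2\nu_{-1}+(t^2-1)\nu_0+\tbinom{t+1}2\nu_1\ge t^2-1+t\sqrt{t^2-1}.
\]
Equality holds for the submultiplicative norm $\nu_j=((t-1)/(t+1))^{j/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apps}(4)]
The Witt algebra is simple and $\mathbb Z$-graded. It has a basis $e_{-1},\dots,e_{p-2}$ with $[e_i,e_j]=(j-i)e_{i+j}$, where terms outside the range are zero. By Lemma \ref{opt}(2), this basis is orthogonal for the optimal norm.

Put $s=\|e_{-1}\|^{-1}$. The relations $[e_{-1},e_i]=(i+1)e_{i-1}\ne0$ for $0\le i\le p-2$ give $\|e_i\|\ge s^i$. Conversely, $\|e_i\|=s^i$ defines a submultiplicative norm for every $s>0$. This proves the formula. The minimum exceeds $3$ because $s^{-1}+1+s\ge3$ and the other terms are positive. The value at $s=1/2$ is less than $4$.
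\end{proof}

\subsection*{Why the classical exponents are integers}
Suppose that $B_S$ has a nondegenerate bilinear form $\beta$ such that, for the optimal norm, $\beta(a,b)\ne0$ implies $\|a\|\,\|b\|\ge1$. A nonzero term of the Gram determinant in an orthogonal basis gives $\prod\|u\|\ge1$. By the inequality of arithmetic and geometric means, $\alpha(S)=\dim B_S$.

For an associative algebra without operators, the radical annihilates every composition factor. So $B_S$ is a product of matrix algebras, and we may take $\beta(a,b)$ to be the sum of the matrix traces of $ab$. Thus finite-dimensional associative algebras have integral exponent in every characteristic.

For a Lie algebra in characteristic $0$, the algebra $B_S$ has the faithful completely reducible module $\bigoplus_{V\in S}V$. So it is reductive, and its centre acts by characters that span the dual of the centre. A generic linear combination of the trace forms of the modules $V$ is then nondegenerate. This recovers the theorem of \cite{Z02}.

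\end{document}
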